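\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\bbT}{{\mathbb{T}}}
\newcommand{\bbP}{{\mathbb{P}}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\calZ}{{\mathcal Z}}
\newcommand{\fre}{\mathfrak{e}}
\newcommand{\veps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\jap}[1]{\langle #1 \rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
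\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title[The Anderson Transition in One Dimension]{Reflectionless Random Potentials and the Anderson Transition in One Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct arbitrarily weak stationary random potentials on $\bbZ$ whose Schr\"odinger operators are reflectionless and purely absolutely continuous on a prescribed set of energies and Anderson localized off that set, with mobility edges in the interior of the spectrum. The potential at a site is a function of independent random variables, of which those at distance more than $n$ have influence $O(e^{-\gamma(n)})$. For regular $\gamma$, we show that such a transition is possible if and only if $\sum\gamma(n)/n^2<\infty$.
\end{abstract}

\maketitle

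\section{Introduction} \label{s1}

This paper concerns discrete Schr\"odinger operators on $\ell^2(\bbZ)$,
\begin{equation} \label{1.1}
(H_Vu)_n=u_{n+1}+u_{n-1}+V_nu_n,
\end{equation}
whose potential is a stationary random sequence with rapidly decaying correlations. We ask whether such an operator can have a {\it mobility edge}, that is, an interior point of the spectrum with purely a.c.\ spectrum on one side and dense pure point spectrum on the other.

Let $\Omega=[-1,1]^\bbZ$, let $\bbP$ be the measure that makes the coordinates independent and uniformly distributed, and let $(Sw)_n=w_{n+1}$. A continuous function $f\colon\Omega\to\bbR$ defines potentials and operators
\begin{equation} \label{1.2}
V(w)_n=f(S^nw),\qquad H_w=H_{V(w)}.
\end{equation}
The Anderson model is the case where $f$ is a function of $w_0$. In general, we measure the range of dependence by
\[
\var_Nf=\sup\{\abs{f(w)-f(w')}\mid w_n=w'_n\text{ for }\abs n\le N\}.
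\]
The covariance of $V_0$ and $V_n$ is $O(\var_Nf)$ for $n>2N$. We call $\gamma\colon[1,\infty)\to(0,\infty)$ a {\it weight\/} if $\gamma(x)/\sqrt x$ is nondecreasing and $\gamma(x)/x$ is nonincreasing. Weights are continuous, increasing, and subadditive. We will consider the condition
\begin{equation} \label{1.3}
\var_Nf=O(e^{-\gamma(N)}).
\end{equation}

We say $H_V$ is {\it localized\/} on a Borel set if its spectral measures are pure point on that set and the corresponding eigenfunctions decay exponentially. For $\Ima z>0$, let $u^\pm(z)$ be the solutions of $H_Vu=zu$ that are $\ell^2$ at $\pm\infty$, with $u_0^\pm=1$. We say $H_V$ is {\it reflectionless\/} on a Borel set $\fre$ if
\[
u^+(E+i0)=\ol{u^-(E+i0)}\qquad\text{for a.e. }E\in\fre.
\]
Breuer--Ryckman--Simon \cite{BRS}, settling a conjecture of Deift--Simon \cite{DS}, showed that this has the dynamical meaning its name suggests: an a.c.\ state with energies in $\fre$ that arrives from $-\infty$ leaves entirely to $+\infty$.

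Let $L(E)$ be the Lyapunov exponent of the family \eqref{1.2}, and let $\calZ=\{E\in\bbR\mid L(E)=0\}$. The following is the basic result of Kotani theory.

\begin{theorem}[Kotani \cite{Ko84,Ko89}; Simon \cite{Si83}] \label{T1.1}
For a.e.\ $w$, $\calZ$ is an essential support of the a.c.\ spectrum of $H_w$. For every $w\in\Omega$, $H_w$ is reflectionless on $\calZ$.
\end{theorem}

The passage from almost every $w$ to every $w$ uses that $\bbP$ has full support and that being reflectionless on a given set survives bounded pointwise limits; see also \cite{Rem}. Thus a one-dimensional random medium has extended states only where it is perfectly transparent. Avila \cite{Av} and Volberg--Yuditskii \cite{VY} showed that transparency does not force almost periodicity, and Avila's examples include weakly mixing ones, obtained as limits of periodic potentials. For rapidly mixing potentials, the known results point to localization; we mention \cite{BoS,CS,KKS,SSB}, the survey \cite{Da}, and especially the following.

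\begin{theorem}[Avila--Damanik--Zhang \cite{ADZ}] \label{T1.2}
Replace $(\Omega,\bbP)$ by a subshift of finite type with a fixed point and a fully supported ergodic measure with local product structure. If $f$ is not constant and $\var_Nf$ decays exponentially, then $\calZ$ is discrete.
\end{theorem}

On the other hand, Izrailev--Krokhin \cite{IK} proposed that correlations can produce mobility edges. Given a function $\psi(\theta)=\sum_m\hat\psi(m)e^{im\theta}$ on $\bbT=\bbR/2\pi\bbZ$ with real Fourier coefficients, let
\begin{equation} \label{1.4}
(\Psi w)_n=\sum_m\hat\psi(m)w_{n+m}.
\end{equation}
For $V=\veps\Psi w$ and $E=2\cos k$, the leading term of $L(E)$ is a constant times $\veps^2\abs{\psi(2k)}^2/\sin^2k$, which vanishes on an interval of energies if $\psi$ vanishes on an arc. These edges have a large physics literature, including microwave experiments \cite{IKM}. They are regarded as only ``effective,'' since higher orders of perturbation theory restore localization \cite{IKM,Lu}. Exact mobility edges have been proved for certain quasiperiodic operators \cite{WXYZZ}.

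Our main result is that there is a true transition for weak, rapidly mixing disorder, and that its location can be prescribed.

\begin{theorem} \label{T1.3}
Let $\gamma$ be a weight with
\begin{equation} \label{1.5}
\sum_{n=1}^\infty\frac{\gamma(n)}{n^2}<\infty,
\end{equation}
and let $\fre\subset(-2,2)$ be a compact set of positive measure with $\fre\cap(-\fre)=\emptyset$. Then there are continuous functions $f$ obeying \eqref{1.3}, with $\norm f_\infty$ arbitrarily small, for which the following hold.
\begin{enumerate}
\item[(a)] $\fre\subset\calZ$, and for every $w$, $H_w$ is reflectionless and purely a.c.\ on $\fre$.
\item[(b)] For a.e.\ $w$, the spectrum of $H_w$ contains $[-2,2]$, and $H_w$ is localized on $\bbR\setminus(\fre\cup-\fre)$.
\item[(c)] If, in addition,
\begin{equation} \label{1.6}
\int_\fre\frac{dE}{\sqrt{4-E^2}}<\frac\pi4,
\end{equation}
then for a.e.\ $w$, $H_w$ is localized on all of $\bbR\setminus\fre$.
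\end{enumerate}
\end{theorem}

For $\fre=[E_1,E_2]$ with $0<E_1<E_2<2$, both $E_1$ and $E_2$ are mobility edges. Condition \eqref{1.6} holds for every compact subset of $(0,\sqrt2\,]$, Cantor sets included. When \eqref{1.6} fails, we do not determine the spectral type on $-\fre$. The function $f$ must be chosen with care, since a generic continuous $f$ gives no a.c.\ spectrum \cite{AD}.

The hypothesis \eqref{1.5} is exactly the right one.

\begin{theorem} \label{T1.4}
Let $\gamma$ be a weight for which \eqref{1.5} fails. If $f$ is continuous, not constant, and obeys \eqref{1.3}, then $L(E)>0$ for a.e.\ $E$, so almost surely $H_w$ has no a.c.\ spectrum.
\end{theorem}

For example, a mobility edge is compatible with $\var_Nf=O(e^{-N/\log^\alpha N})$ if and only if $\alpha>1$. The same threshold governs the existence of a.c.\ spectrum in the setting of Theorem~\ref{T1.2}; see the end of Section~\ref{s4}. In dynamical terms, we get

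\begin{corollary} \label{C1.5}
In the situation of Theorem~\ref{T1.3}{\rm(c)}, for a.e.\ $w$, the space $\ell^2(\bbZ)$ is the orthogonal sum of three infinite dimensional invariant subspaces. The first is spanned by exponentially decaying eigenfunctions. Under $e^{-itH_w}$, the states of the second travel from $-\infty$ to $+\infty$ and those of the third from $+\infty$ to $-\infty$, with no reflection.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{T1.3} with \cite[Theorems~1.1 and~1.3]{BRS}.
\end{proof}

Theorem~\ref{T1.3} comes from a more general, deterministic result. It says that a higher order correction turns the approximate transparency of Izrailev--Krokhin into exact transparency. Put $\jap n=1+\abs n$ and
\[
\Gamma=\{2k\mid 0<k<\pi,\ 2\cos k\in\fre\}\subset\bbT.
\]
Let $\calD$ be the space of functions $y$ on $\bbT$ with $\sum_{m\ne0}\abs{\hat y(m)}e^{K\gamma(\abs m)}<\infty$ for every $K$.

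\begin{theorem} \label{T1.6}
Let $\gamma$ and $\fre$ be as in Theorem~\ref{T1.3}. Let $\psi\in\calD$ have real Fourier coefficients and vanish on $\Gamma$. Then there are $\veps_*,C>0$ and a map $\calV$ from $[-\veps_*,\veps_*]^\bbZ$ to bounded real sequences, continuous in the product topology and commuting with $S$, such that $\calV(0)=0$ and:
\begin{enumerate}
\item[(i)] For all $w$ and all $E\in\fre$, all transfer matrices of $H_{\calV(w)}$ at energy $E$ have norm at most $C$.
\item[(ii)] If $w_n=w'_n$ for $\abs n\le N$, then $\abs{\calV(w)_0-\calV(w')_0}\le Ce^{-\gamma(N)}$.
\item[(iii)] If $\norm w_\infty,\norm{w'}_\infty\le\veps\le\veps_*$, then
\begin{equation} \label{1.7}
\bigl|[\calV(w)-\calV(w')-\Psi(w-w')]_n\bigr|\le C\veps^{1/2}\sum_m\frac{\abs{w_m-w'_m}}{\jap{n-m}^{10}}.
\end{equation}
\end{enumerate}
\end{theorem}

The key to the proof is to treat the potential as an unknown. Boundedness of transfer matrices follows from the existence of a small solution of a Riccati equation with parameter $\theta\in\Gamma$. We extend that equation artificially to all $\theta\in\bbT$ and let the noise $w$ act only off $\Gamma$. Every frequency is resonant for a general $w$. But on the full circle, the obstructions to solving the linearized equation form a single real sequence, and the potential supplies exactly one real sequence with which to cancel them. The use of counterterms and of analytic smoothing goes back to Moser \cite{Mo} (see also \cite{Ze}), and conjugation to nonconstant rotations is a theme of \cite{AFK,AK}.

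For localization, one cannot vary the potential at a single site, since that would destroy transparency. We instead move all the $w_n$ at once, in a polynomially decaying direction along which \eqref{1.7} makes the potential increase. Then we adapt the spectral averaging argument of Kotani \cite{Ko86} and Simon--Wolff \cite{SW}.

We prove Theorem~\ref{T1.6} in Section~\ref{s2}, Theorem~\ref{T1.3} in Section~\ref{s3}, and Theorem~\ref{T1.4} in Section~\ref{s4}.

\section{The Reflectionless Energies} \label{s2}

Throughout this section, $\gamma$, $\fre$, and $\psi$ are as in Theorem~\ref{T1.6}, and constants $C$ depend only on them. Since $E\mapsto-E$ corresponds to $\theta\mapsto-\theta$, we have $\Gamma\cap(-\Gamma)=\emptyset$. In particular, $0\notin\Gamma$.

Let $E=2\cos k$ with $0<k<\pi$, and let $\zeta=e^{ik}$. If we write $u_n=x_n+y_n$ and $u_{n-1}=\zeta^{-1}x_n+\zeta y_n$, then $H_vu=Eu$ becomes
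\begin{equation} \label{2.1}
\begin{pmatrix}x_{n+1}\\y_{n+1}\end{pmatrix}
=\begin{pmatrix}\zeta&0\\0&\zeta^{-1}\end{pmatrix}
\begin{pmatrix}1+\tau_n&\tau_n\\ \bar\tau_n&1+\bar\tau_n\end{pmatrix}
\begin{pmatrix}x_n\\y_n\end{pmatrix},
\qquad\tau_n=\frac{iv_n}{2\sin k}.
\end{equation}
These matrices lie in $SU(1,1)$ and act on the unit disk by M\"obius maps. We want to extend this action from $\theta=2k\in\Gamma$ to all $\theta$.

We use two classical facts about $\calD$. First, by \eqref{1.5}, for any two disjoint compact subsets of $\bbT$ there is a function in $\calD$, with values in $[0,1]$, equal to $1$ on the first and $0$ on the second (Ingham \cite{In}; see \cite[Chap.~1]{Bj}). Second, \eqref{1.5} implies $\gamma(x)/x\to0$, so $\calD$ is an intersection of Banach algebras with maximal ideal space $\bbT$. Hence it contains the logarithm of each of its strictly positive elements.

Choose such cutoffs $\chi$ and $\chi_0$, with $\chi=1$ on $\Gamma$, $\chi=0$ on $-\Gamma$, $\chi_0$ even, $\chi_0(0)=1$, and $\chi_0=0$ on $\Gamma$. Set
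\[
\phi(\theta)=\tfrac{i\pi}2(\chi(\theta)-\chi(-\theta))-\tfrac12\log(2-2\cos\theta+\chi_0(\theta)),\qquad g=e^\phi.
\]
Then $\phi\in\calD$ has real Fourier coefficients, and $g(2k)=i/(2\sin k)$ for $2k\in\Gamma$.

For $0\le\sigma\le1$, let $\calA_\sigma$ be the real Banach algebra of $2\pi$-periodic functions with real Fourier coefficients that are continuous on $\abs{\Ima\theta}\le\sigma$ and analytic in its interior. The norm $\norm{\cdot}_\sigma$ is the supremum over this strip. We also set
\[
\norm y_{\sigma,12}=\max_{0\le i\le12}\norm{y^{(i)}}_\sigma,\qquad y^*(\theta)=y(-\theta),\qquad\Av y=\hat y(0).
\]
Thus $y^*=\bar y$ on the real axis, and $\Av y$ is the mean of $y$ over a period on any horizontal line in the strip.

For small $r\in\calA_0$ and small $v,w\in\bbR$, define
\begin{equation} \label{2.2}
M(r,v,w)=e^{i\theta}\,\frac{ar+b}{b^*r+a^*},\qquad a=1+vg,\quad b=g\,(v-w\psi).
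\end{equation}
Given a sequence $w$, we will look for functions $r_n$ and real numbers $v_n$ with
\begin{equation} \label{2.3}
r_{n+1}=M(r_n,v_n,w_n),\qquad n\in\bbZ.
\end{equation}
We call $(r,v)$ a {\it $\delta$-solution\/} for $w$ if \eqref{2.3} holds and $\norm{r_n}_{0,12}$, $\abs{v_n}$, $\abs{w_n}$ are at most $\delta$ for all $n$. For $\theta\in\Gamma$, $w$ drops out of \eqref{2.2}, and $M$ is the M\"obius action of the matrix in \eqref{2.1}.

We measure differences by
\[
D(r,r')=\frac{r-r'}{q\,(1-r'^*r)},\qquad q=e^{i\theta}g.
\]
For two small triples $(r,v,w)$ and $(r',v',w')$, we claim that
\begin{equation} \label{2.4}
D\bigl(M(r,v,w),M(r',v',w')\bigr)=e^{i\theta+\ell}D(r,r')+h\,(v-v')-\kappa\,(w-w'),
\end{equation}
where, with $a,b$ evaluated at $(v',w')$,
\begin{equation} \label{2.5}
\ell=\log(a+br'^*)-\log(a^*+b^*r'),\qquad\text{so that}\quad\ell^*=-\ell.
\end{equation}
Indeed, when $(v,w)=(v',w')$, \eqref{2.4} is the quotient of the identities
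\begin{align*}
M(r)-M(r')&=\frac{e^{i\theta}(aa^*-bb^*)(r-r')}{(b^*r+a^*)(b^*r'+a^*)},\\
1-M(r')^*M(r)&=\frac{(aa^*-bb^*)(1-r'^*r)}{(b^*r+a^*)(br'^*+a)}.
\end{align*}
In general, we define $h$ and $-\kappa$ as the averages, over the segment from $(v',w')$ to $(v,w)$, of the $v$- and $w$-derivatives of the left side of \eqref{2.4}.

The functions $\ell,h,\kappa$ are fixed analytic expressions in the small quantities $r,r',r'^*,v,v',w,w'$ and in $e^{i\theta},\phi,\phi^*,\psi,\psi^*$. They equal $0,1,\psi$ when the small quantities vanish. So, by the chain rule, if the small quantities have $\norm\cdot_{\sigma,12}$-norm at most $\delta$, with $\delta$ small, then
\begin{equation} \label{2.6}
\norm\ell_{\sigma,12}+\norm{h-1}_{\sigma,12}+\norm{\kappa-\psi}_{\sigma,12}\le C\delta.
\end{equation}
This holds for $\sigma=0$. It also holds for $\sigma>0$ if $\phi,\psi$ are replaced by elements of $\calA_\sigma$ with $\norm\cdot_{\sigma,12}$-norm at most $C$.

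Given a sequence $\ell_n$, put $\lambda_n=e^{i\theta+\ell_n}$ and define $P_{nm}$ for all $n,m\in\bbZ$ by
\begin{equation} \label{2.7}
P_{nn}=1,\qquad P_{n,m-1}=P_{nm}\lambda_m.
\end{equation}

\begin{lemma} \label{L2.1}
Let $0\le\sigma\le1$, $\ell_n\in\calA_\sigma$, $\ell_n^*=-\ell_n$, and $\norm{\ell_n}_{\sigma,12}\le\delta\le\frac12$. Then
\begin{equation} \label{2.8}
\abs{P_{nm}}\le e^{-\sigma\abs{n-m}/2}\qquad\text{on the line }\Ima\theta=\sigma\sgn(n-m),
\end{equation}
and for $y,y_0\in\calA_\sigma$,
\begin{equation} \label{2.9}
\abs{\Av(P_{nm}y)-\hat y_0(m-n)}\le C\bigl(\delta\norm{y_0}_{\sigma,12}+\norm{y-y_0}_{\sigma,12}\bigr)\frac{e^{-\sigma\abs{n-m}/2}}{\jap{n-m}^{10}}.
\end{equation}
\end{lemma}

\begin{proof}
The case $n=m$ is trivial, so let $d=n-m\ne0$. Then $P_{nm}=e^{id\Theta}$, where $\Theta=\theta-i\tilde\ell$ and $\tilde\ell$ is the average of $\abs d$ consecutive $\ell_j$. The function $\Theta$ is real on the real axis, and $\abs{\Theta'-1}\le\frac12$. This gives \eqref{2.8}. Eleven integrations by parts along the line in \eqref{2.8} give
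\begin{equation} \label{2.10}
\abs{\Av(P_{nm}y)}\le C\abs d^{-11}e^{-\sigma\abs d/2}\norm y_{\sigma,12}.
\end{equation}
Apply this to $y-y_0$. Next, let $P^t_{nm}$ be built from the functions $t\ell_j$, $0\le t\le1$. Then $\Av(P^0_{nm}y_0)=\hat y_0(m-n)$ and $\partial_t\Av(P^t_{nm}y_0)=d\,\Av(P^t_{nm}\tilde\ell y_0)$. Estimating this by \eqref{2.10} and integrating in $t$ proves \eqref{2.9}.
\end{proof}

This already gives uniqueness and the estimate \eqref{1.7}.

\begin{theorem} \label{T2.2}
Let $\delta$ be small, and let $(r,v)$ and $(r',v')$ be $\delta$-solutions for $w$ and $w'$. Then
\[
\bigl|[v-v'-\Psi(w-w')]_n\bigr|\le C\delta\sum_m\jap{n-m}^{-10}\abs{w_m-w'_m}.
\]
In particular, $w=w'$ implies $v=v'$.
\end{theorem}

\begin{proof}
By \eqref{2.4}, $\xi_m=D(r_m,r'_m)$ obeys
\[
\xi_{m+1}-\lambda_m\xi_m=h_m(v_m-v'_m)-\kappa_m(w_m-w'_m).
\]
Multiply by $P_{nm}$, apply $\Av$, and sum over $m$. By \eqref{2.7}, the left side telescopes, and by \eqref{2.10} with $\sigma=0$, the boundary terms tend to zero. By \eqref{2.6} and \eqref{2.9}, the result has the form
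\[
(1+K_1)(v-v')=(\Psi+K_2)(w-w'),\qquad\abs{(K_i)_{nm}}\le C\delta\jap{n-m}^{-10}.
\]
The matrix norm $\sup_{n,m}\jap{n-m}^{10}\abs{K_{nm}}$ is submultiplicative up to a constant and is finite for $\Psi$. So we may invert $1+K_1$ by a Neumann series, and the estimate follows.
\end{proof}

For existence, we need to solve the linearized equation by a rule of finite range.

\begin{theorem} \label{T2.3}
There is $\delta_0>0$ with the following property. Let $0<\sigma\le1$ and $N\ge1$. Let $\ell_n,h_n,F_n\in\calA_\sigma$ obey
\[
\ell_n^*=-\ell_n,\qquad\norm{\ell_n}_{\sigma,12}+\norm{h_n-1}_{\sigma,12}\le\delta_0,\qquad\norm{F_n}_\sigma\le\eta.
\]
Then there are $\xi_n\in\calA_\sigma$ and $\nu_n\in\bbR$ with
\begin{align}
\norm{\xi_n}_\sigma+\abs{\nu_n}&\le C\sigma^{-2}\eta, \label{2.11}\\
\norm{\xi_{n+1}-\lambda_n\xi_n-h_n\nu_n-F_n}_\sigma&\le C\sigma^{-4}e^{-\sigma N/4}\eta. \label{2.12}
\end{align}
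Moreover, $(\xi_n,\nu_n)$ is a continuous function, the same for every $n$, of the data $(\ell_{n+m},h_{n+m},F_{n+m})_{\abs m\le N}$.
\end{theorem}

\begin{proof}
Define a bounded operator from $\ell^\infty(\bbZ,\calA_\sigma\times\bbR)$ to $\ell^\infty(\bbZ,\calA_\sigma)$ by
\[
\calL(\xi,\nu)_n=\xi_{n+1}-\lambda_n\xi_n-h_n\nu_n.
\]
Let $p_n\equiv1$, or $p_n=e^{-\sigma\abs{n-n_0}/4}$ for some $n_0$, and write $\abs x_p=\sup_np_n\norm{x_n}$. We first show that
\begin{equation} \label{2.13}
\abs{(\xi,\nu)}_p\le C\sigma^{-2}\abs{\calL(\xi,\nu)}_p.
\end{equation}
Suppose $\calL(\xi,\nu)=F$. Since $\xi$ is bounded, telescoping and \eqref{2.8} give
\begin{equation} \label{2.14}
\xi_{n+1}=\begin{cases}\phantom{-}\sum_{m\le n}P_{nm}(F_m+h_m\nu_m),&\Ima\theta=\sigma,\\[2pt]
-\sum_{m>n}P_{nm}(F_m+h_m\nu_m),&\Ima\theta=-\sigma.\end{cases}
\end{equation}
The means of $\xi_{n+1}$ over the two lines agree, so
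\[
\sum_m\Av(P_{nm}h_m)\,\nu_m=-\sum_m\Av(P_{nm}F_m).
\]
By \eqref{2.9} with $y_0=1$, the matrix on the left differs from the identity by an operator of $\abs\cdot_p$-norm at most $C\delta_0\le\frac12$. By \eqref{2.8}, the right side has $\abs\cdot_p$-norm at most $C\sigma^{-1}\abs F_p$. Thus $\abs\nu_p\le C\sigma^{-1}\abs F_p$. Now \eqref{2.14} and the maximum principle give \eqref{2.13}.

Next, we show that $\calL$ is onto. Suppose first that $\ell_n\equiv0$ and $h_n\equiv1$, so that $\calL(\xi,\nu)=(S-z)\xi-\nu$ with $z=e^{i\theta}$. Write $F=\sum_mz^mF^{(m)}$, where the $F^{(m)}$ are real sequences with $\norm{F^{(m)}}_\infty=O(e^{-\sigma\abs m})$. Put
\[
\nu=-\sum_mS^mF^{(m)},\qquad\xi=\sum_m\frac{z^m-S^m}{S-z}\,F^{(m)}.
\]
The quotient is a sum of $\abs m$ monomials $\pm z^iS^j$ with $\abs i\le\abs m$, so the series for $\xi$ converges uniformly on smaller strips. Off the real axis, it equals $(S-z)^{-1}(F+\nu)$. Hence $\xi$ is bounded, each $\xi_n$ is continuous up to the boundary, and $\calL(\xi,\nu)=F$. In general, the coefficients $t\ell_n$ and $1+t(h_n-1)$, $0\le t\le1$, give a norm continuous path of operators that obey \eqref{2.13} uniformly. By the method of continuity, $\calL$ is invertible.

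Finally, let $x=\calL^{-1}F$. Let $x^{[n]}$ be the corresponding solution when $(\ell_m,h_m,F_m)$ is replaced by $(0,1,0)$ for $\abs{m-n}>N$. The sequence $\calL(x-x^{[n]})$ is bounded by $C\sigma^{-2}\eta$ and vanishes for $\abs{m-n}\le N$. By \eqref{2.13} with $n_0=n$,
\[
\norm{x_n-x^{[n]}_n}\le C\sigma^{-4}e^{-\sigma N/4}\eta.
\]
So $(\xi_n,\nu_n)=x^{[n]}_n$ has all the required properties.
\end{proof}

We can now solve \eqref{2.3} by Newton's method.

\begin{theorem} \label{T2.4}
Let $\veps$ be small. For every $w\in[-\veps,\veps]^\bbZ$, there is a $2\veps^{1/2}$-solution $(r,v)$. The map $w\mapsto v$ is continuous in the product topology and commutes with $S$. Changing $w$ outside $[-N,N]$ changes $v_0$ by at most $C_\veps e^{-\gamma(N)}$.
\end{theorem}

\begin{proof}
Multiplying $\gamma$ by a constant changes neither $\calD$ nor \eqref{2.3}. So we may assume $\gamma(1)\ge1$, and it is enough to prove the last assertion with $\gamma/54$ in place of $\gamma$. For $j\ge0$, define $t_j,\eta_j,N_j,\sigma_j$ by
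\[
t_j=(\tfrac32)^j\log\tfrac1\veps,\qquad\eta_j=e^{-t_j},\qquad\gamma(N_j)=t_j,\qquad\sigma_j=\frac{1+2^{-j}}2\,\frac{t_j}{N_j}.
\]
Since $\gamma$ is a weight, $t_j/N_j$ is nonincreasing, $N_{j+1}\ge\frac32N_j$, and $N_j\le t_j^2$. For small $\veps$, we have $\sigma_0\le1$ and $2^j\le t_j^2$. Therefore
\begin{equation} \label{2.15}
\sigma_j\ge\tfrac12t_j^{-1},\qquad\sigma_j-\sigma_{j+1}\ge\tfrac14t_j^{-3}.
\end{equation}

Let $\phi_j$ and $\psi_j$ be the Fourier series of $\phi$ and $\psi$ truncated to $\abs m\le N_j$. Let $M_j,D_j,q_j$ be defined using $\phi_j,\psi_j$. For $1\le\abs m\le N_j$, we have $\sigma_j\abs m\le\gamma(\abs m)$. So, by the definition of $\calD$,
\begin{equation} \label{2.16}
\norm{\phi_j}_{\sigma_j,12}\le C,\qquad\norm{\phi_{j+1}-\phi_j}_{\sigma_{j+1}}\le C\eta_j^2,
\end{equation}
and the same holds for $\psi_j$.

Starting with $r^0=0$ and $v^0=0$, we construct $r^j_n\in\calA_{\sigma_j}$ and $v^j_n\in\bbR$ such that, for all $n$,
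\begin{align}
\norm{M_j(r^j_n,v^j_n,w_n)-r^j_{n+1}}_{\sigma_j}&\le t_j\eta_j, \label{2.17}\\
\norm{r^{j+1}_n-r^j_n}_{\sigma_{j+1},12}+\abs{v^{j+1}_n-v^j_n}&\le\eta_j^{1/2}. \label{2.18}
\end{align}
For $j=0$, the left side of \eqref{2.17} is at most $C\veps\le t_0\eta_0$.

Assume \eqref{2.17} at stage $j$ and \eqref{2.18} at all earlier stages. Then $\norm{r^j_n}_{\sigma_j,12}+\abs{v^j_n}\le2\veps^{1/2}$. Put
\[
\tilde r_{n+1}=M_j(r^j_n,v^j_n,w_n),\qquad F_n=D_j(\tilde r_{n+1},r^j_{n+1}),
\]
so that $\norm{F_n}_{\sigma_j}\le Ct_j\eta_j$. Let $\ell_n,h_n$ be the coefficients in \eqref{2.4}, for $M_j$, when both triples equal $(r^j_n,v^j_n,w_n)$. By \eqref{2.5}, \eqref{2.6}, and \eqref{2.16}, Theorem~\ref{T2.3} applies with $\sigma=\sigma_j$. Take $N=8N_j$, so that $e^{-\sigma N/4}\le\eta_j$. We get $(\xi,\nu)$ of size at most $Ct_j^3\eta_j$, with the left side of \eqref{2.12} at most $Ct_j^5\eta_j^2$. Define
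\[
r^{j+1}_n=\frac{r^j_n+q_j\xi_n}{1+q_j\xi_n(r^j_n)^*},\qquad v^{j+1}_n=v^j_n+\nu_n.
\]
Then $D_j(r_n^{j+1},r_n^j)=\xi_n$. By \eqref{2.4} and the definition of $D_j$, we have in $\calA_{\sigma_j}$
\begin{align*}
D_j\bigl(M_j(r^{j+1}_n,v^{j+1}_n,w_n),\tilde r_{n+1}\bigr)&=\lambda_n\xi_n+h_n\nu_n+O(t_j^6\eta_j^2),\\
D_j\bigl(r^{j+1}_{n+1},\tilde r_{n+1}\bigr)&=\xi_{n+1}-F_n+O(t_j^6\eta_j^2).
\end{align*}
By \eqref{2.12}, the right sides differ by $O(t_j^6\eta_j^2)$. Since $D_j(\,\cdot\,,\tilde r_{n+1})$ is uniformly bi-Lipschitz near zero, so do the first arguments on the left. By \eqref{2.16}, replacing $M_j$ by $M_{j+1}$ adds $O(\eta_j^2)$ in $\calA_{\sigma_{j+1}}$. As $\eta_{j+1}=\eta_j^{3/2}$, this proves \eqref{2.17} at stage $j+1$. By \eqref{2.15} and the Cauchy estimates, the left side of \eqref{2.18} is at most $Ct_j^{39}\eta_j\le\eta_j^{1/2}$. The smallness required of $\veps$ does not depend on $j$, so the induction is complete.

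By \eqref{2.17} and \eqref{2.18}, $(r^j,v^j)$ converges on the real axis to a $2\veps^{1/2}$-solution $(r,v)$, uniformly in $n$ and $w$. Stage $j$ increases the range of dependence on $w$ by at most $8N_j+1$, and $\sum_{i\le j}9N_i\le27N_j$. So $v^{j+1}_n$ is a continuous function, the same for every $n$, of $(w_{n+m})_{\abs m\le27N_j}$. This gives continuity and commutation with $S$. If $27N_j\le N<27N_{j+1}$, then changing $w$ outside $[-N,N]$ changes $v_0$ by at most
\[
2\sum_{i>j}\eta_i^{1/2}\le4e^{-t_{j+1}/2}\le4e^{-\gamma(N)/54},
\]
because $\gamma(N)\le27\gamma(N_{j+1})$. Smaller $N$ only affect the constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.6}]
Fix a small $\veps_*$ and let $\calV(w)$ be the sequence $v$ of Theorem~\ref{T2.4} for $\veps=\veps_*$. This gives (ii). By Theorem~\ref{T2.2}, $\calV(0)=0$, and if $\norm w_\infty\le\veps\le\veps_*$, then Theorem~\ref{T2.4} for $\veps$ produces the same $v$. So (iii) is Theorem~\ref{T2.2} with $\delta=2\veps^{1/2}$.

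Let $E\in\fre$ and $\theta=2k$. By \eqref{2.3}, the product of the matrices \eqref{2.1} from site $m$ to site $n$ maps $r_m(\theta)$ to $r_n(\theta)$. The elements of $SU(1,1)$ that map some point of $\{\abs r\le\frac12\}$ into this same disk form a compact set. The change of basis leading to \eqref{2.1} and its inverse are bounded uniformly on $\fre$. This proves (i).
\end{proof}

\section{The Localized Energies} \label{s3}

We now prove Theorem~\ref{T1.3}. Choose an even, nonnegative $\psi\in\calD$ with
\begin{equation} \label{3.1}
\psi(0)=1,\qquad\{\theta\mid\psi(\theta)=0\}=\Gamma\cup(-\Gamma).
\end{equation}
A countable sum of cutoffs with rapidly decreasing positive coefficients, symmetrized and normalized, will do. With $\calV$ from Theorem~\ref{T1.6} and a small $\veps\le\veps_*$, set
\begin{equation} \label{3.2}
f(w)=\calV(\veps w)_0,\qquad\text{so that}\quad V(w)=\calV(\veps w).
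\end{equation}
Then $f$ is continuous, \eqref{1.3} holds, and $\norm f_\infty\le C\veps$.

By Theorem~\ref{T1.6}(i), $\fre\subset\calZ$, so every $H_w$ is reflectionless on $\fre$ by Theorem~\ref{T1.1}. Bounded transfer matrices at $E$ imply that both half-line $m$-functions stay bounded, with imaginary parts bounded below, as $z\to E$ vertically \cite{Si96}. Hence the diagonal Green's functions stay bounded, and the singular parts of the spectral measures give no weight to $\fre$. This proves (a). Since $V(0)=0$ and $\bbP$ has full support, almost every $V(w)$ is arbitrarily small on arbitrarily long intervals. So the spectrum almost surely contains $[-2,2]$.

The rest of (b) and (c) follows from Theorems~\ref{T3.1} and~\ref{T3.4} below.

We recall some scattering theory (see, e.g., \cite[Chap.~10]{Te}). Let $V\in\ell^1$ be real, $E=2\cos k$, $0<k<\pi$, and $\zeta=e^{ik}$. The Jost solution is determined by
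\begin{equation} \label{3.3}
u_n=\zeta^n-\sum_{m>n}\frac{\sin k(m-n)}{\sin k}\,V_mu_m.
\end{equation}
As $n\to-\infty$, $u_n=A\zeta^n+B\zeta^{-n}+o(1)$, where $\abs A^2-\abs B^2=1$ and
\begin{equation} \label{3.4}
A=1+\frac{\sum_m\zeta^{-m}V_mu_m}{\zeta-\zeta^{-1}},\qquad B=-\frac{\beta(V,k)}{\zeta-\zeta^{-1}},\qquad\beta(V,k)=\sum_m\zeta^mV_mu_m.
\end{equation}
If $H_V$ is reflectionless on a set, then a.e.\ point $E$ of that set lies in $(-2,2)$ and has $\beta(V,k)=0$.

Write $\check V(\theta)=\sum_mV_me^{im\theta}$. Iterating \eqref{3.3} gives, for fixed $k$ and small $\norm V_1$,
\begin{equation} \label{3.5}
\beta(V,k)=\check V(2k)-\frac{\calB(V,V)}{2\sin k}+O(\norm V_1^3),
\end{equation}
where $\calB$ is the bounded symmetric bilinear form on $\ell^1$ given by
\[
\calB(U,U')=\sum_{n,m}\sin(k\abs{n-m})\,\zeta^{n+m}U_nU'_m.
\]
Also, the substitution $u_n\mapsto(-1)^n\bar u_n$ shows that
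\begin{equation} \label{3.6}
\beta(V,\pi-k)=-\ol{\beta(-V,k)}.
\end{equation}

\begin{theorem} \label{T3.1}
$L(E)>0$ for a.e.\ $E\notin\fre\cup(-\fre)$. If \eqref{1.6} holds, then $L(E)>0$ for a.e.\ $E\notin\fre$.
\end{theorem}

\begin{proof}
Let $w$ be a finitely supported sequence of rationals. By \eqref{1.7},
\begin{equation} \label{3.7}
\norm{\calV(tw)-t\Psi w}_1=O(t^{3/2})\qquad\text{as }t\downarrow0.
\end{equation}
Since $\psi$ is even, $U=\Psi w$ has $\check U=\psi\check w$. When $\norm{tw}_\infty\le\veps$, the sequence $\calV(tw)$ is one of the potentials \eqref{3.2}, so it is reflectionless on $\calZ$. Thus there is $\calZ'\subset\calZ\cap(-2,2)$, of full measure in $\calZ$, such that
\[
\beta(\calV(tw),k)=0\qquad\text{whenever }2\cos k\in\calZ',
\]
for all these $w$ and all small rational $t$. Take $w=\delta_0$, divide by $t$, and let $t\downarrow0$. By \eqref{3.5} and \eqref{3.7}, $\psi(2k)=0$. By \eqref{3.1}, $\calZ'\subset\fre\cup(-\fre)$.

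Now assume \eqref{1.6}, and suppose $\calZ\cap(-\fre)$ has positive measure. Since $\fre\subset\calZ$, there is $E=2\cos k\in\fre$ with both $E$ and $-E$ in $\calZ'$. By \eqref{3.6}, $\beta(\pm\calV(tw),k)=0$. Add these two equations, divide by $t^2$, and let $t\downarrow0$. We find $\calB(\Psi w,\Psi w)=0$. By continuity and polarization,
\begin{equation} \label{3.8}
\calB(\Psi w,\Psi w')=0\qquad\text{for all complex }w,w'\in\ell^1.
\end{equation}

Condition \eqref{1.6} says that the zero set of $\psi$ has measure less than $\pi$. So there is $p$ with $\psi(k+p)\psi(k-p)\ne0$. As $\psi(2k)=0$, we have $\cos p\ne\cos k$. Let $\check U$ and $\check U'$ be smooth nonnegative functions, positive at $k+p$ and $k-p$ respectively, and supported in small neighborhoods of these points. Then $U,U'\in\Psi\ell^1$. Moreover, $\zeta^nU_n=x_{n+1}+x_{n-1}-Ex_n$ for the $\ell^1$ sequence $x$ with
\[
\check x(\theta)=\frac{\check U(k+\theta)}{2\cos\theta-2\cos k}.
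\]
The same difference operator maps $\sin(k\abs n)$ to $2\sin k\,\delta_0$. So
\[
\calB(U,U')=2\sin k\sum_mx_m\zeta^mU'_m=\frac{\sin k}{2\pi}\int_\bbT\frac{\check U(k+\theta)\check U'(k-\theta)}{\cos\theta-\cos k}\,d\theta.
\]
The integrand has one sign and is not zero at $\theta=p$. This contradicts \eqref{3.8}.
\end{proof}

We turn to localization. For a bounded potential $V$, let $\rho_V$ be the sum of the spectral measures of $\delta_0$ and $\delta_1$. Let $\calG(V)$ be the set of real $E$ for which $H_Vu=Eu$ has a nonzero solution $u^+$ decaying exponentially at $+\infty$ and a nonzero solution $u^-$ decaying exponentially at $-\infty$.

If $E\in\calG(V)$, a polynomially bounded solution has zero Wronskian with both $u^\pm$, so it decays exponentially at both ends. For $\rho_V$-a.e.\ $E$, there is a nonzero polynomially bounded solution (see, e.g., \cite{Da}). Therefore
\begin{equation} \label{3.9}
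\rho_V(O\setminus\calG(V))=0\quad\Rightarrow\quad H_V\text{ is localized on }O.
\end{equation}

The next lemma is in the spirit of Howland \cite{Ho} and Kiselev--Last--Simon \cite{KLS}. What matters is that the exceptional set does not depend on the perturbation.

\begin{lemma} \label{L3.2}
For each bounded $V$, there is a Lebesgue null set $\calN_V$ such that $\calG(V)\setminus\calN_V\subset\calG(V+W)$ for all real $W$ with $W_n=O(\jap n^{-10})$.
\end{lemma}

\begin{proof}
The Green's function $G_{nm}$ of $H_V$ is the Stieltjes transform of a measure of total variation at most $1$. By the weak $L^1$ bound for such transforms, the set where $\abs{G_{nm}(E+i0)}>s$ has measure at most $C/s$. By the Borel--Cantelli lemma, for $E$ outside a null set $\calN_V$,
\begin{equation} \label{3.10}
\abs{G_{nm}(E+i0)}\le C_E\jap n^2\jap m^2\qquad\text{for all }n,m.
\end{equation}
Include the eigenvalues of $H_V$ in $\calN_V$.

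Let $E\in\calG(V)\setminus\calN_V$. Then $u^\pm$ are independent, and we normalize them by $u_n^-u_{n+1}^+-u_{n+1}^-u_n^+=1$. For fixed $m$, the $\ell^2$ sequence $x_n=u^-_{\min(n,m)}u^+_{\max(n,m)}$ obeys $(H_V-E)x=\delta_m$. As $E$ is not an eigenvalue, the spectral theorem gives $G_{nm}(E+i0)=x_n$. Put $U_n^\pm=\abs{u_n^\pm}+\abs{u_{n+1}^\pm}$. By \eqref{3.10} and the normalization,
\[
U_n^-U_n^+\ge1,\qquad U_n^-U_m^+\le C_E'\jap m^4\quad\text{for }0\le n\le m.
\]
So $K_{nm}=u_n^-u_m^+-u_n^+u_m^-$ obeys, for $0\le n\le m$,
\[
\abs{K_{nm}}\,\frac{U_m^+}{U_n^+}\le(U_n^-U_m^+)^2+U_m^-U_m^+\le C_E''\jap m^8.
\]
Since $\sum\jap m^8\abs{W_m}<\infty$, the equation
\[
y_n=u_n^+-\sum_{m>n}K_{nm}W_my_m,\qquad n\ge n_0,
\]
can be solved by contraction in the norm $\sup_{n\ge n_0}\abs{y_n}/U_n^+$ when $n_0$ is large. The solution is nonzero, decays exponentially, and extends to a solution of $H_{V+W}y=Ey$. The argument at $-\infty$ is the same.
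\end{proof}

Our averaging lemma combines the Birman--Solomyak formula \cite{BiS} with an $L^2$ bound for the spectral shift, as in \cite{CHN}.

\begin{lemma} \label{L3.3}
Let $V^s$, $s_0\le s\le s_1$, be bounded potentials with
\begin{equation} \label{3.11}
C^{-1}\jap n^{-10}\le\frac{V_n^s-V_n^{s'}}{s-s'}\le C\jap n^{-10}\qquad\text{for all }n\text{ and }s\ne s'.
\end{equation}
If $\calN$ is a Borel set of Lebesgue measure zero, then $\rho_{V^s}(\calN)=0$ for a.e.\ $s$.
\end{lemma}

\begin{proof}
Restrict $H_{V^s}$ to $[-N,N]$. Let $E_j(s)$ be its eigenvalues, $\varphi_j^s$ the normalized eigenvectors, and $\rho^N_s$ the analog of $\rho_{V^s}$. The eigenvalues are simple and Lipschitz in $s$, and for a.e.\ $s$,
\[
E_j'(s)=\sum_n(\partial_sV_n^s)\abs{\varphi^s_j(n)}^2\ge C^{-1}\bigl(\abs{\varphi^s_j(0)}^2+\abs{\varphi^s_j(1)}^2\bigr).
\]
Hence, for any open set $J$,
\[
\int_{s_0}^{s_1}\rho_s^N(J)\,ds\le C\int_J\Xi(E)\,dE,\qquad\Xi(E)=\#\{j\mid E_j(s_0)\le E<E_j(s_1)\}.
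\]
Pass from $V^{s_0}$ to $V^{s_1}$ one site at a time. This writes $\Xi=\sum_n\Xi_n$, where $0\le\Xi_n\le1$ by interlacing and $\int\Xi_n=V_n^{s_1}-V_n^{s_0}$ by taking traces. So $\norm\Xi_2\le C\sum_n\jap n^{-5}$, uniformly in $N$. Since $\rho_s^N\to\rho_{V^s}$ weakly and $J$ is open, Fatou's lemma gives
\[
\int_{s_0}^{s_1}\rho_{V^s}(J)\,ds\le C\abs J^{1/2}.
\]
Now take $J\supset\calN$ of arbitrarily small measure.
\end{proof}

\begin{theorem} \label{T3.4}
Let $\veps$ in \eqref{3.2} be small enough, and let $O$ be a Borel set on which $L>0$ a.e. Then $H_w$ is localized on $O$ for a.e.\ $w$.
\end{theorem}

\begin{proof}
Let $c_n=(1+\abs n/R)^{-10}$. The ratio $c_{n+m}/c_n$ lies between $(1+\abs m/R)^{-10}$ and $(1+\abs m/R)^{10}$. So, as $R\to\infty$, $(\Psi c)_n/c_n\to\psi(0)=1$ uniformly in $n$. Fix $R$ so that this ratio lies in $[\frac34,\frac54]$. We have $\sum_m\jap{n-m}^{-10}c_m\le C_Rc_n$. Thus, for small $\veps$, \eqref{1.7} gives
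\begin{equation} \label{3.12}
\tfrac12\veps c_n\le\frac{V(w+sc)_n-V(w+s'c)_n}{s-s'}\le\tfrac32\veps c_n
\end{equation}
for all distinct $s,s'$ in the compact interval $I_w=\{s\mid w+sc\in\Omega\}$.

Let $\calE$ be the set of $w\in\Omega$ with $\rho_{V(w)}(O\setminus\calG(V(w)))>0$. It is a Borel set, because $\{(w,E)\mid E\in\calG(V(w))\}$ is an $F_\sigma$ and $w\mapsto\rho_{V(w)}$ is weakly continuous. By \eqref{3.9}, we must show $\bbP(\calE)=0$.

By the theorems of Oseledets and Fubini, $O\setminus\calG(V(w))$ has Lebesgue measure zero for a.e.\ $w$. Fix such a $w$. By \eqref{3.12} and Lemma~\ref{L3.2}, a single null set contains $O\setminus\calG(V(w+sc))$ for all $s\in I_w$. By Lemma~\ref{L3.3}, the set of $s\in\bbR$ with $w+sc\in\calE$ has measure zero. By Fubini's theorem again,
\[
\bbP\{w\mid w+sc\in\calE\}=0\qquad\text{for a.e. }s.
\]
On the other hand, $w_n$ and $w_n+sc_n$ can be coupled to agree outside an event of probability at most $\abs sc_n$. So the laws of $w$ and $w+sc$ differ by at most $\abs s\sum_nc_n$ on every Borel subset of $\bbR^\bbZ$. Thus $\bbP(\calE)\le\abs s\sum_nc_n$ for a.e.\ $s$, and $\bbP(\calE)=0$.
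\end{proof}

This completes the proof of Theorem~\ref{T1.3}.

\section{The Quasianalytic Case} \label{s4}

It remains to prove Theorem~\ref{T1.4}. As in Kirsch--Kotani--Simon \cite{KKS}, we test the a.c.\ spectrum on special potentials in the support of the measure. We use the following theorem of Beurling (see \cite[Chap.~VII.B]{Koo}): an absolutely convergent Fourier series $F$ with
\begin{equation} \label{4.1}
\sum_{N=1}^\infty\frac1{N^2}\log\biggl(\,\sum_{m\ge N}\abs{\hat F(m)}\biggr)=-\infty
\end{equation}
that vanishes on a set of positive measure vanishes identically.

\begin{proof}[Proof of Theorem~\ref{T1.4}]
Suppose $\calZ$ has positive measure. Subtracting a constant, we may assume $f(0)=0$. Let $w\in\Omega$ have finite support, and let $V=V(w)$. We will show $V=0$. Since such $w$ are dense, it follows that $f$ is constant.

By \eqref{1.3} and subadditivity, $V_n=O(e^{-\gamma(\abs n)})$. By Theorem~\ref{T1.1}, $\beta(V,k)$ vanishes for a set of $k$ of positive measure. For $y_n=\zeta^{-n}u_n$, \eqref{3.3} reads
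\begin{equation} \label{4.2}
y_n=1-\sum_{m>n}Q_{m-n}(\zeta)V_my_m,\qquad Q_d(\zeta)=\zeta+\zeta^3+\dots+\zeta^{2d-1}.
\end{equation}
Iterating, we get
\begin{equation} \label{4.3}
\beta=\sum_{j\ge0}(-1)^j\sum_{m_0<\dots<m_j}\zeta^{2m_0}V_{m_0}\prod_{i=1}^jQ_{m_i-m_{i-1}}(\zeta)V_{m_i}.
\end{equation}
Each term is a Laurent polynomial in $\zeta$ with no power above $2m_j$. Since $m_i-m_{i-1}\le\jap{m_i}\jap{m_{i-1}}$, its coefficients have $\ell^1$ norm at most $\prod_{i=0}^j\jap{m_i}^2\abs{V_{m_i}}$. Moreover, $\prod_m(1+\jap m^2\abs{V_m})<\infty$. So $\beta$ is an absolutely convergent Fourier series in $k$, and
\[
\sum_{m\ge N}\abs{\hat\beta(m)}\le C\sum_{m\ge N/2}\jap m^2\abs{V_m}\le Ce^{-\gamma(N)/4}.
\]
As \eqref{1.5} fails, \eqref{4.1} holds, and $\beta\equiv0$. Hence $\abs A=1$ for $\abs\zeta=1$, $\zeta\ne\pm1$.

By \eqref{3.4},
\[
(1-\zeta^2)A=1-\zeta^2-\zeta\sum_mV_my_m.
\]
The expansion used for \eqref{4.3} shows that this function is analytic in the unit disk and continuous on its closure. On the circle, its modulus is $\abs{1-\zeta^2}\le\abs{t-\zeta^2}$ for every $t>1$. Dividing by $t-\zeta^2$, using the maximum principle, and letting $t\downarrow1$, we get $\abs A\le1$ in the disk. But $A(0)=1$, so $A\equiv1$ and $\sum_mV_my_m\equiv0$.

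By \eqref{4.2}, the first two Taylor coefficients of this last sum are $\sum_mV_m$ and $-\sum_{m<n}V_mV_n$. Both vanish, so $\sum_mV_m^2=0$.
\end{proof}

\begin{remark}
Let $X$ be a topologically mixing subshift of finite type with more than one point and with a fixed point $(\dots,a,a,\dots)$, and give it any fully supported ergodic measure. Then a nonconstant $f$ on $X$ that obeys \eqref{1.3} and produces a.c.\ spectrum exists if and only if \eqref{1.5} holds. Necessity follows from the proof above, since Theorem~\ref{T1.1} holds in this setting and the points $x$ with $x_n=a$ for all but finitely many $n$ are dense. For sufficiency, let $w(x)_n$ be $0$ if $x_n=a$ and $1$ otherwise, and put $f(x)=\calV(\veps w(x))_0$, with $\psi$ as in \eqref{3.1}. By \eqref{3.7}, $f$ is not constant for small $\veps$, and $L=0$ on $\fre$ by Theorem~\ref{T1.6}(i).
\end{remark}

\end{document}
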